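# Finite-time blow-up for the unforced 2-D inhomogeneous Navier–Stokes equations with horizontal viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct classical finite-energy solutions of the two-dimensional inhomogeneous incompressible Navier–Stokes equations with horizontal viscosity on $\mathbb T\times\mathbb R$ that become singular in finite time. There is no force, no boundary and no vacuum. The initial velocity is smooth and may be arbitrarily small. The initial density is $C^{1,\alpha}$ and uniformly close to $1$. The proof builds a cascade of thin density filaments, each of which stretches the next. The timing of the cascade is encoded in the initial density, far from the singular point.

## 1. Introduction

An incompressible fluid of variable density, whose viscosity acts only horizontally, obeys
$$
\text{(HINS)}\qquad \partial_t\rho+u\cdot\nabla\rho=0,\qquad \rho(\partial_tu+u\cdot\nabla u)-\partial_x^2u+\nabla\Pi=0,\qquad \operatorname{div}u=0. \tag{1.1}
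$$
We work on $\Omega=\mathbb T\times\mathbb R$, with points $z=(x,y)$, and ask whether classical solutions stay classical.

Two neighbouring systems are globally regular. With the full Laplacian, this goes back to Ladyzhenskaya and Solonnikov [11]; see [14] for bounded densities. With horizontal viscosity and constant density, it follows from the maximum principle for the vorticity; see [7, 12].

For (1.1) itself, Abidi, Gui and Zhang [1] proved global well-posedness for $u_0\in H^2$ and $\nabla\rho_0\in L^\infty\cap\dot H^1$. They assume that the horizontal oscillation of $\rho_0$ is small, and that $\|u_0\|_{H^1}$ is small in terms of these norms. Gao, Peng and Yao [9] treated small velocities with vacuum at infinity.

Without viscosity, Córdoba, Laín-Sanclemente and Martínez-Zoroa [4] obtained blow-up with a force, and the recent preprint [15] concerns blow-up without one. We show that horizontal viscosity does not prevent singularities.

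**Main results.** For solenoidal $u_0$, let $F_0=\partial_x^2u_0+\nabla\Delta^{-1}\operatorname{div}(u_0\cdot\nabla u_0)$ be the initial acceleration at constant density. We assume
$$
u_0^1\text{ is even and }u_0^2\text{ is odd in }y,\qquad F_0^1|_{y=0}\not\equiv0,\qquad F_0^1\,\partial_xu_0^2\not\equiv0. \tag{1.2}
$$

**Theorem 1.1.** *There is $\alpha>0$ with the following property. Let $u_0\in H^\infty(\Omega)$ be solenoidal and satisfy (1.2). For all sufficiently small $T>0$ and all $\varepsilon>0$ there is $\rho_0\in C^{1,\alpha}$, with $\rho_0-1$ compactly supported and $\|\rho_0-1\|_{L^\infty}\le\varepsilon$, for which (1.1) has a unique solution in the class*
$$
\rho\in L^\infty_{\rm loc}([0,T[;C^{1,\alpha}),\qquad u\in C([0,T[;H^2\cap C^{1,\alpha}),\qquad \partial_tu\in L^2_{\rm loc}([0,T[;L^2\cap L^\infty).
$$
*This solution is classical for $0<t<T$, and $u$, $\partial_xu$ are bounded on $[0,T[\times\Omega$. However,*
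$$
\limsup_{t\uparrow T}\|\nabla\rho(t)\|_{L^\infty}=\infty,\qquad \int_0^T\|\operatorname{curl}u(t)\|_{L^\infty}\,dt=\infty .
$$

**Remark 1.1.** Condition (1.2) holds for $u_0=\eta\nabla^\perp(ye^{-y^2}\sin2\pi x)$ with $\eta\ne0$ small. There is no conflict with [1]: our density has a large Lipschitz norm, and we do not claim that $\nabla\rho_0\in\dot H^1$. Unforced blow-up in that class, or from $C^\infty$ densities, is not decided here.

**Challenges and methodology.** Cascades in which one layer amplifies the next were developed for inviscid fluids in [4, 5, 13, 2]. Singularities of $C^{1,\alpha}$ Euler flows were first constructed in [8]. Here viscosity damps the velocity of every fine layer unless the layer is almost exactly horizontal.

A horizontal density filament in an accelerating fluid creates a strong shear, which diffuses along its line. Suppose the filament returns to the horizontal $m$ times, and the line is slightly bent between returns. A nearby point of the line then sees a hyperbolic map, which stretches the next filament. Three difficulties arise.

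First, the tilt rate $\partial_xu^2$ must oscillate infinitely often before $T$, with no force available. We use distant density waves. Each becomes horizontal at a chosen instant and then emits a pulse through the pressure. Using the mean effect of oscillations is reminiscent of convex integration [6], but here the waves are part of the data.

Second, stability losses must be polynomial, with exponents independent of $m$. We obtain this from Hörmander's commutator mechanism [10].

Third, each filament disturbs the timing of the later ones. We bound this disturbance by striated regularity, in the spirit of [3], and cancel it by Brouwer's theorem.

**Notations.** We write $v=u^2$, $c=\partial_xv$, $D_t=\partial_t+u\cdot\nabla$ and $F=D_tu$. The Leray projector is $\mathbb P$, the flow is $\Phi_{s,t}$, and the *Jacobians* of a trajectory are the matrices $D\Phi_{s,t}$ along it. The *angle* of a vector is its angle with the horizontal line.

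Constants are chosen in this order:

1. $r=111$, and absolute integers $K_0$, $K_1=K_0+70$ and $K$.
2. A large integer $J$, and then $k=\lceil2.1J^2\rceil$ and $M=100J^2$.
3. A large Sobolev index $K_*$.
4. A large integer $A$, and then $m=4A^3J^2$.
5. A small $\varepsilon_0\le\varepsilon$, and finally a large $N$.

Constants in $\lesssim$ may depend on everything except $N$. **Exponents denoted by $C$ never depend on $A$ or $m$.** The symbol $o(1)$ refers to $N\to\infty$, uniformly in all auxiliary parameters. We set $\varepsilon(N)=\varepsilon_0-1/\log N$.

## 2. Polynomial stability

We use the standard local theory: $H^\infty$ data without vacuum give a smooth solution, which persists while its $H^6$ norm is bounded. It follows from the energy estimates below on a short interval.

Let $u_b$ be the solution with $\rho\equiv1$ and datum $u_0$, and let $F_b$ be its acceleration. By symmetry, $u_b^2=0$ on the axis $y=0$. Take $T$ so small that $T(1+\|\nabla u_b\|_{L^\infty})\le1/100$ and, using (1.2), that the following objects exist:

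- a trajectory $z_b$ on the axis along which $F_b^1\neq0$;
- a union $\mathcal B$ of two closed discs, mirror images of each other, along whose trajectories $F_b^1\partial_xu_b^2\ne0$.

Consider a smooth pair $(\rho,u)$ on $[0,T]$ with $\operatorname{div}u=0$, $D_t\rho=0$, $u(0)=u_0$ and $\rho_0-1\in C_c^\infty$. Trajectories starting in $\mathcal B\cup\operatorname{supp}(\rho_0-1)$ are called *marked*.

**Definition 2.1.** The pair is *$N$-admissible* if the following hold.

**(A1)** The quantities $\|F-F_b\|_{L^2_tL^\infty}$, $\sup_{t\ge T/2}\|F-F_b\|_{L^\infty}$ and
$$
\sup_t\Big(\|(\rho-1,\,u-u_b,\,\partial_x(u-u_b))\|_{L^\infty}+\|\rho_x\|_{L^\infty_yL^2_x}+\|(\rho_y,\,\partial_y(u-u_b))\|_{L^4}\Big)
$$
are at most $\varepsilon(N)$.

**(A2)** There are disjoint *active* intervals $I_i\subset\,]T/2,T[$ and numbers $Q_i\ge2$ with $\prod Q_i\le N$. Outside these intervals, $|\nabla(u-u_b)|\le\varepsilon(N)$ everywhere. On $I_i$, each marked trajectory is of one of two types:

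- *calm*: $|\nabla(u-u_b)|\le\varepsilon(N)$ along it;
- *tilting*: $|c|+|D_tc|\ge1/N$ along it, and its Jacobians on $I_i$ are at most $Q_i$.

Trajectories from $\mathcal B$ are always calm.

The linearized system is
$$
D_t\vartheta+U\cdot\nabla\rho=f_0,\qquad \rho(D_tU+U\cdot\nabla u)+\vartheta F-U_{xx}+\nabla q=f,\qquad\operatorname{div}U=0. \tag{2.1}
$$

**Proposition 2.1.** *Let $(\rho,u)$ be $N$-admissible. Let $B$ bound its space-time derivatives of order at most $j+4$, and write $\mathcal C=(N+B)^{C_j}$, where $C_j$ depends only on $j$.*

*(a) Suppose that $f_0$ and the initial $\vartheta$ are supported on marked trajectories. Then, from any initial time, $\|(\vartheta,U)\|_{L^\infty H^j}\lesssim\mathcal Cd$. Here $d$ is the $H^j$ norm of the data plus the $L^2H^j$ norm, or the $L^1H^j$ norm, of $(f_0,f)$.*

*(b) Let $j\ge10$. If $(\rho,u)$ solves (1.1) up to a force with $\|f\|_{L^2H^j}\ll\mathcal C^{-1}$, then the exact solution with the same data is smooth on $[0,T]$. It differs from $(\rho,u)$ by $O(\mathcal C\|f\|_{L^2H^j})$ in $L^\infty H^j$.*

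*(c) If $(\rho,u)$ solves (1.1), then*
$$\|(\rho-1,u)\|_{L^\infty H^j}\lesssim\big(N+\|(\rho-1,u)\|_{L^\infty H^{10}}+\|(\rho_0-1,u_0)\|_{H^j}\big)^{C_j}.$$

*Proof.* The $L^1$ version of (a) follows from the other one by Duhamel's formula. For $i\le j$ put
$$X_i=d+\|(\vartheta,U)\|_{L^\infty H^i}+\|U_x\|_{L^2H^i}.$$

**• The $L^2$ estimate.** Since $\nabla U^2=(U^2_x,-U^1_x)$, (A1) gives
$$
\|U\cdot\nabla\rho\|_{L^2}+\|U\cdot\nabla u\|_{L^2}\lesssim\|U^1\|_{L^2_yL^\infty_x}+\|U^2\|_{H^1}\lesssim\|U\|_{L^2}+\|U_x\|_{L^2}. \tag{2.2}
$$
The energy inequality yields $X_0\lesssim d$.

**• The estimate of $D_tU$.** Let $R_i=\|D_tU\|_{L^2H^{i-1}}+\|U_x\|_{L^\infty H^{i-1}}$ and $R_0=0$. A derivative $W$ of $U$ of order at most $i-1$ satisfies
$$\rho D_tW-W_{xx}+\nabla q'=g,\qquad \|g\|_{L^2L^2}\lesssim\mathcal C(X_{i-1}+R_{i-1}).$$
Test against the solenoidal field $D_tW-W\cdot\nabla u$. The viscous term gives $\frac12\frac d{dt}\|W_x\|_{L^2}^2$, plus terms bounded by $\mathcal C\|W_x\|_{L^2}\|W\|_{H^1}$. By induction,
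$$
R_i\lesssim\mathcal C(X_{i-1}X_i)^{1/2}. \tag{2.3}
$$

**• The gain where $c\ne0$.** We have $[\partial_x,D_t]=u^1_x\partial_x+c\partial_y$. Apply this to $W$, multiply by $cW_y$ and integrate by parts:
$$
\begin{aligned}
\iint c^2W_y^2={}&-\Big[\int cW_xW_y\Big]-\iint D_tW\big((cW_y)_x+(cW_x)_y\big)\\
&+\iint W_x\big((D_tc)W_y-cu^1_yW_x\big).
\end{aligned} \tag{2.4}
$$
Hence $\|c\nabla^iU\|_{L^2L^2}\lesssim Y_i:=\mathcal CX_{i-1}^{1/4}X_i^{3/4}$.

**• The estimate of order $i$.** A derivative of $U$ of order $i$ is bounded in $L^2L^2$ by $X_{i-1}$, unless it is $\partial_y^iU^1$. In the differentiated equation, the coefficients of $\partial_y^iU^1$ involve only $\rho$ and $u_x$, which are bounded. Commutators with $\rho$ are controlled by (2.3). Therefore
$$
\tfrac d{dt}\|\sqrt\rho\,\nabla^iU\|_{L^2}^2+\|\nabla^iU_x\|_{L^2}^2\lesssim(1+\|F\|_{L^\infty})\|\nabla^i(\vartheta,U)\|_{L^2}^2+e(t),\qquad\int e\lesssim Y_i^2. \tag{2.5}
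$$

The function $\vartheta$ is supported on marked trajectories. Along them, up to a term of $L^2$ norm $O(\mathcal CX_{i-1})$,
$$
|\nabla^i\vartheta(t)|\lesssim\int^t|D\Phi_{s,t}|^i\,|\nabla\rho\cdot\nabla^iU|(s)\,ds .
$$
Let $\mathfrak g(t)\le N$ be the product of the $Q_n$ over the active intervals that begin before $t$. If the trajectory is not tilting at time $s$, then $|D\Phi_{s,t}|\lesssim\mathfrak g(t)/\mathfrak g(s)$.

Among its tilting times, those with $|c|\le\kappa$ have measure $O(\mathcal C\kappa)$. Use Cauchy–Schwarz on that set, (2.4) on the other tilting times, and (2.2) elsewhere. This gives
$$
\frac{\|\nabla^i\vartheta(t)\|_{L^2}}{\mathfrak g(t)^i}\lesssim\int^t\frac{\|\nabla^i(U,U_x)\|_{L^2}}{\mathfrak g(s)^i}\,ds+\mathcal C(\kappa^{-1}Y_i+\kappa^{1/2}X_i).
$$
Multiply (2.5) by the nonincreasing function $\mathfrak g^{-2i}$. Gronwall's lemma then applies with a constant independent of $N$, and gives $X_i\lesssim\mathcal C(\kappa^{-1}Y_i+\kappa^{1/2}X_i)$. Taking $\kappa\ll\mathcal C^{-2}$, we get $X_i\lesssim\mathcal CX_{i-1}$. This proves (a).

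**• The nonlinear estimates.** In (b), the difference solves (2.1), with $D_t$ and the inertial factor $\rho$ taken from the exact solution. While $X_j\ll\mathcal C^{-1}$, Lemma A.1 keeps the relevant trajectories and their Jacobians close to the marked ones. All other new terms are quadratic and lose no derivative. Thus $X_j\lesssim\mathcal C(d+X_j^2)$, and a continuity argument concludes.

For (c), differentiate (1.1) $i\ge11$ times. The terms of top order are those treated above. By the product rules in Sobolev spaces, the others are bounded by a polynomial in $X_{i-1}$ times $1+R_i$. Induction on $i$ concludes. ∎

By the $L^2$ estimate and interpolation, the solutions constructed below depend continuously on their data in $C([0,T];H^{K_*-1})$.

## 3. Steering the flow from a distance

Fix a smooth initial arc, and let $\Gamma(t)$ be its image under the flow. Given a trajectory $z_*$ on $\Gamma$, we measure $(x,y)$ from $z_*(t)$. When $\Gamma(t)$ is locally a graph $y=h(t,x)$, put
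$$h_j(t)=\partial_x^jh(t,0),\qquad v_j(t)=\partial_x^jv(t,z_*(t)).$$
Differentiating the kinematic equation of a material graph gives
$$
h_j'=v_j+\sum_{i\le j}a_{ji}h_i, \tag{3.1}
$$
where the $a_{ji}$ are polynomials in the $h_i$ and in the derivatives of $u$ at $z_*$.

**Definition 3.1.** Let $(\rho,u)$ be an $N$-admissible solution with $\|(\rho-1,u)\|_{L^\infty H^{K_*}}\le N$. We call $z_*$ a *centre of level $N$, time $T_0$ and slope $\delta$* if the following hold.

**(C1)** The active intervals end before $T_0-1/N$, and on them $|c|+|D_tc|\ge1/N$ along $z_*$. The interval $[0,T]$ is divided into at most $m+1$ *blocks* such that:

- within each block, the Jacobians of $z_*$ are at most $N$;
- each block except the first and last stretches the tangent of $\Gamma$ at $z_*$ by at least $3-\varepsilon(N)$;
- the last block contains $T_0-1/N$;
- all active intervals except the last lie in the first block, and $\prod_i2\sup_{s,t\in I_i}|D\Phi_{s,t}|\le N$ along $z_*$, the product being taken over these intervals.

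**(C2)** We have $\rho(T_0)=1$ within distance $1/N$ of $z_*(T_0)$, and
$$|z_*(T_0)-z_b(T)|+T-T_0+\big\|(\rho(T_0)-1)\,|z-z_*(T_0)|^{-k-3}\big\|_{L^2}\le\varepsilon(N).$$

**(C3)** We have $v_j^{(l)}(T_0)=0$ for $1\le j\le k$ and $l<r$. Also $h_1(T_0)=\delta$, and $h_j(T_0)=0$ for $2\le j\le K_1$. For $t\le T_0$, the tangent at $z_*$ has angle at least $|\delta|/4$.

We denote by $\Lambda$ the total stretching of this tangent on $[0,T]$.

**Proposition 3.1.** *Let $g_1,\dots,g_k\in C_c^\infty(\mathbb R)$ depend affinely on a parameter $p$ in a cube, and let $\epsilon>0$. Suppose that $\varepsilon_0$ is small and $N$ is large. Let $\tau\le N^{-C}$, and let $z_*$ be a centre of level $N$, time $T_0$ and slope $\delta=\tau^{32}$. Put $\mathfrak t=(t-T_0)/\tau$ and $\langle t\rangle=\tau+|t-T_0|$.*

*There is a smooth perturbation of $\rho_0$, supported in $\mathcal B$ and continuous in $p$ and in the given solution, such that the new solution $(\tilde\rho,\tilde u)$ has the following properties. Derivatives are taken up to order $k+M+2K$.*

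*(i) It is $N^2$-admissible, and its $H^{K_*}$ norm is at most $\tau^{-C}$. Its derivatives of order $n$ are $O(N^C\tau^{-3n})$. The increments of $\rho,u,F$ are $O(\tau)$ in $H^5$.*

*(ii) Away from the trajectories of $\mathcal B$, the increment $U=\tilde u-u$ satisfies*
$$
|\nabla^nU|\le N^C\delta\big(\tau\langle t\rangle^{-2}+\mathbf 1_{t>T_0}\big),\qquad|\partial_t^l\nabla^nU|\le N^C\delta\tau^{-1}\langle t\rangle^{-l}\quad(t\ge T/2).
$$

*(iii) There is a trajectory $\tilde z_*$ on $\tilde\Gamma$ satisfying (C1) at level $N^2$, with $\tilde\Lambda=(1+o(1))\Lambda$. Its position and tangent direction differ from the old ones by $O(N^C\delta)$, and by $o(\delta)$ for $t\le T_0-\tau^{1/2}$. Moreover,*
$$
\Big|\frac{d^l}{d\mathfrak t^l}\Big(\frac\tau\delta\tilde v_j-g_j(\mathfrak t)\Big)\Big|\le\epsilon\qquad(j\le k,\ l\le M+K,\ |\mathfrak t|\le\tau^{-1/2}), \tag{3.2}
$$
$$
\Big|\tilde h_j-h_j-\delta\int_{-\infty}^{\mathfrak t}g_j\Big|\le\delta\big(\epsilon+N^C|t-T_0|\big)\qquad(j\le K_1,\ \mathfrak t\ge-\tau^{-1/2}). \tag{3.3}
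$$

*Proof.* **• The choice of the waves.** Let $\mathcal K_j(z)$ be the value at $z_b(T)$ of $\partial_x^j$ of the second component of $\mathbb P(\delta_ze_1)$. These functions are odd in $y$ and analytic away from $z_b(T)$. Their singularities have different orders, so they are linearly independent on every open set.

Put $G_\gamma(\mathfrak t)=\int_{-\infty}^{\mathfrak t}e^{-\gamma(\mathfrak t^3-s^3)/3}ds$. By Lemma A.3, we can approximate the $g_j$, with their primitives and $M+K$ derivatives, uniformly within $\epsilon/4$ by finite sums
$$
\tfrac12\sum_\nu\omega_\nu(p)\,F_b^1(T,z_\nu)\,\mathcal K_j(z_\nu)\,G_{\gamma_\nu}(\mathfrak t-\mathfrak t_\nu),\qquad\gamma_\nu=|\partial_xu_b^2(T,z_\nu)|^2 . \tag{3.4}
$$
Here the $z_\nu$ lie in the interior of the image of $\mathcal B$ at time $T$ under the base flow.

Reflecting $z_\nu$ reverses the sign of its term. We may therefore take the $\omega_\nu$ continuous and nonnegative. Moving the points slightly makes them distinct. Choose bumps $b_\nu$ with $\int b_\nu^2=1$, on small disjoint discs about the initial positions of the $z_\nu$. These choices precede that of $\varepsilon_0$.

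Let $\lambda=\tau^{-3/2}$ and $t_\nu=T_0+\tau\mathfrak t_\nu$, extending $u$ slightly beyond $T$ if necessary. Let $\varphi_\nu$ be the transported function equal to $y$ at time $t_\nu$. We add to $\rho_0$ the function
$$\tau^{15}\sum_\nu\sqrt{\omega_\nu}\,b_\nu\cos\big(\lambda\varphi_\nu(0,\cdot)\big).$$
Along trajectories from $\mathcal B$, $c$ keeps its sign and the Jacobians are close to the identity. Hence $\partial_x\varphi_\nu=(t-t_\nu)\gamma$, where $|\gamma|\asymp1$ and $\gamma$ has derivatives $O(N^C)$.

**• The WKB expansion.** Say that an amplitude has *size $e$* if its spatial derivatives are $O(N^Ce)$, and if the same holds away from $t=0$ after applying powers of $\langle t\rangle\partial_t$.

For a source $\mathsf be^{in\lambda\varphi}$ with $n\neq0$, we seek a solution of (2.1) in the form
$$U=\nabla^\perp\big((in\lambda)^{-1}\mathsf ae^{in\lambda\varphi}\big),\qquad\vartheta=\mathsf de^{in\lambda\varphi}.$$
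The pressure removes the component along $\nabla\varphi$. To leading order, $\mathsf d$ solves a transport equation and
$$
\rho D_t\mathsf a+n^2\lambda^2\varphi_x^2\,\mathsf a=(\mathsf b-\mathsf dF)\cdot\nabla^\perp\varphi/|\nabla\varphi|^2,\qquad\mathsf a(0)=0. \tag{3.5}
$$
In the variable $\mathfrak t$, the damping is a smooth positive multiple of $(\mathfrak t-\mathfrak t_\nu)^2$. Integrating along trajectories shows that $\lambda^2\langle t\rangle^2\mathsf a$ and $D_t\mathsf a$ have the size $e$ of the right-hand side.

The largest omitted terms are $\lambda\varphi_x\nabla\mathsf a$ and $\lambda\nabla\varphi_x\,\mathsf a$. They have size $e/(\lambda\tau)=\tau^{1/2}e$. The contribution of $U\cdot\nabla\rho$ to $\mathsf d$ has size $\tau^2e$. Iteration therefore solves (2.1) to any order in $\tau$.

Nonoscillating sources are solved by Proposition 2.1(a), with time derivatives recovered from the equation. Now expand (1.1) in powers of $\tau^{15}=\lambda^{-10}$. Each interaction loses at most $N^C\lambda^2$, so a finite expansion leaves a residual smaller than any prescribed power of $\tau$.

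By Lemma A.1, we may replace the approximate density by the exactly transported one, and the resulting pair is $N^2$-admissible. Proposition 2.1(b) gives the exact solution, with a negligible remainder. The number of derivatives used here fixes $K_*$. Lemma A.1 and Proposition 2.1(c) restore the $H^{K_*}$ bound. This proves (i).

**• The mean flow.** Let $\mathfrak m$ be the nonoscillating part of the product $\vartheta U$ of the first-order terms. The quadratic mean sources in (2.1) are $-D_t\mathfrak m$ in the momentum equation, together with terms of size $O(N^C\delta\tau\langle t\rangle^{-2})$.

Let $Y=\rho^{-1}(\mathfrak m-\nabla q)$ be solenoidal. The mean velocity is $-Y+W$, where $W$ solves (2.1) with sources of that last size. The $L^1$ form of Proposition 2.1(a) gives $W=O(N^C\delta\tau/\langle t\rangle)$ before $T_0$, and $W=O(N^C\delta)$ afterwards. Higher-order terms are $o(\delta\tau)$. This proves (ii).

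For $|\mathfrak t|\le\tau^{-1/2}$, equation (3.5) gives
$$
\mathfrak m=-\frac\delta{2\tau}\sum_\nu\omega_\nu b_\nu^2\frac{F^1}\rho\,G_{c^2/\rho}(\mathfrak t-\mathfrak t_\nu)\,e_1+O\Big(\frac{N^C\delta\tau^{-1/2}}{1+\mathfrak t^2}\Big),
$$
also after differentiation in $\mathfrak t$. Here the bumps are transported, and all coefficients are frozen at $T_0$.

We have $Y=\mathbb P\mathfrak m-\mathbb P((\rho-1)Y)$ and $\|Y\|_{L^2}\lesssim\|\mathfrak m\|_{L^2}$. By (C2), the first $k$ derivatives of the last term near the centre are $O(\varepsilon_0\|\mathfrak m\|_{L^2})$. So, by (A1), $(\tau/\delta)\partial_x^jU^2$ is within $\epsilon/4$ of (3.4) there, with its primitive and derivatives.

**• The new centre.** Apply Lemma A.2 up to time $T_0-\tau^{1/2}$, with $\eta=N^C\delta\tau^{1/2}$. Choose $\tilde z_*$ on the normal through $z_*$ at that time. Afterwards the flow is calm, so (ii) gives the stated distances.

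By (C3), the old velocity contributes only $O(N^C\delta)$ to $\tilde v_j$ and its $\mathfrak t$-derivatives when $|\mathfrak t|\le\tau^{-1/2}$. This gives (3.2). Finally subtract the two equations (3.1), and use (ii) and $h_j=O(N^C(\delta+|t-T_0|))$. This gives (3.3). ∎

## 4. A thin filament of density

Given $N$, define
$$
\tau_1=N^{-A},\quad\tau=\tau_1^A,\quad\delta_1=\tau_1^{32},\quad\delta=\tau^{32},\quad P=\tau^{-J},
$$
$$
\ell=P^{-1},\quad w=P^{-J},\quad L=\tau^{0.55},\quad S=P^3.
$$
The filament will have length $\ell$ and thickness $w$. It will produce a shear $S$ at distance $L$. We start from a centre of level $N$, time $T$ and slope $\delta_1$, with $\Lambda\le P^{10}$.

We write $X\preceq Y$ if $X\lesssim P^CY$, where $C$ depends only on the number of derivatives involved, **and not on $J$**. This notation is used only for an absolute number of derivatives, which fixes $K$. We then take $J$ so large that all these powers $P^C$ are at most $w^{-1/10000}$.

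### 4.1. Preparation of the flow

We apply Proposition 3.1 twice and impose finitely many exact conditions. By (3.1)–(3.3), each normalized quantity to be prescribed is within $O(\epsilon)$ of a derivative or an integral of some $g_j$. These linear functionals are independent.

We take $g=g^0+\epsilon_1\sum p_\nu g^\nu$ with $|p_\nu|\le1$. Here $g^0$ satisfies the limiting conditions, the $g^\nu$ are dual to the functionals, and $\epsilon\ll\epsilon_1\ll1$. The conditions then read
$$
p_\nu+e_\nu=0,\qquad|e_\nu|\le\tfrac12, \tag{4.1}
$$
with $e_\nu$ continuous in all parameters. They are solved in Section 5.

**• The first perturbation.** It has time scale $\tau_1$ and $T_0=T$. Put $T'=T-\tau_1$. Take $g_j^0=0$ for $j\ge2$. Choose $g_1^0$ so that:

- $1+\int_{-\infty}^{\mathfrak t}g_1^0$ is positive for $\mathfrak t<-1$ and vanishes at $-1$;
- $g_1^0=(\mathfrak t+1)^r$ near $-1$, $g_1^0>0$ on $]-1,0[$, and $g_1^0=-\mathfrak t^r$ near $0$.

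We impose
$$
v_j^{(l)}(T')=0\ \ (j\le k,\ l<r),\qquad h_1(T')=\delta,\qquad h_j(T')=0\ \ (2\le j\le K_1). \tag{E1}
$$
The parameters dual to $g_j^{(l)}(0)$, for $l<r$, are reserved for later.

Under (E1), Taylor's formula and (3.1) show that the tangent at the centre has angle
$$
\gtrsim\delta+N_1^{-C}|t-T'|^{r+1}\quad\text{on }[0,T],\qquad N_1:=\tau_1^{-C}. \tag{4.2}
$$
We thus have a centre of level $N_1$, time $T'$ and slope $\delta$. By the choice of $A$, every $N_1^C$ is smaller than any fixed power of $1/\tau$ that we need.

**• The second perturbation.** It has time scale $\tau$ and $T_0=T'$. Take $g_1^0=\mathfrak f'$, where:

- $\mathfrak f=1$ outside $[0,m+1]$;
- $\mathfrak f=(\mathfrak t-i)^M$ near each $i=1,\dots,m$, and $\mathfrak f>0$ elsewhere;
- $|\mathfrak f'|+|\mathfrak f''|>0$ at the other points of $[\frac12,m+\frac12]$.

The other $g_j^0$ vanish near the integers.

Put $t_i=T'+i\tau$. Let $y=H_i(t,x)$ be the material curve that is the horizontal line through the centre at time $t_i$. Let $x_1=L$. Let $z_i(t)$ be the trajectory through $(x_i,0)$ at time $t_i$, and let $x_{i+1}=(1+o(1))L$ be its abscissa at time $t_{i+1}$. We impose
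$$
\begin{gathered}
v_j^{(l)}(t_i)=0\ \ (j\le k,\ l\le M-2),\quad\text{except that }v_1'(t_i)=w/\tau;\\
H_i(t_{i+1},x)=\delta x^{2J}(x-x_{i+1})+O(x^{k+1})\quad(i<m);\\
h(t_1,x)=x^{K_0+1}\eta(x),\qquad\eta(L)=0,\quad\eta'(L)=\delta .
\end{gathered}\tag{E2}
$$
The last two conditions have the form (4.1). Indeed, define $\eta$ through the Taylor remainder of $h$. Since $N_1^CL^{69}\ll\delta$, the numbers $\eta(L)$ and $\eta'(L)$ differ by $o(\delta)$ from two Taylor coefficients of $h$.

In the rest of this section, $(\rho,u)$ is the solution after both perturbations, and (E1), (E2) hold. Its derivatives are $\preceq1$. Near the centre, its spatial derivatives are $O(N_1^C)$.

**• The geometry near $t_i$.** Let
$$\mathcal J_i=\{|t-t_i|\le\tau/2\},\qquad\mathcal J_0=\{t\in[0,T]:|t-t_i|\ge\tau/3\text{ for all }i\}.$$
On $\mathcal J_i$ write $\mathfrak t=(t-t_i)/\tau$. By (E2) and (3.2),
$$
v_j=\mathbf 1_{j=1}w\mathfrak t+\delta\tau^{-1}\mathfrak t^{M-1}\gamma_j(\mathfrak t),\qquad\gamma_1(0)=M\kappa_i,\quad\tfrac12\le\kappa_i\le2, \tag{4.3}
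$$
with $\gamma_j$ bounded in $C^K$. Integrate (3.1) for $H_i$, and use $0.48k\ge1.008J^2$. For $|x|\le5\tau^{0.48}$ we get
$$
H_i=\delta\mathfrak t^M\sum_{j=1}^k\bar\gamma_j(\mathfrak t)x^j+H^\flat,\qquad\bar\gamma_1\asymp1,\qquad|(\tau\partial_t)^l\partial_x^nH^\flat|\lesssim\tau w\quad(l,n\le K), \tag{4.4}
$$
with $\bar\gamma_j$ bounded in $C^K$.

Let $(\xi_i,\zeta_i)$ be the position of a particle at time $t_i$. Then
$$
|c|+|D_tc|\gtrsim\delta\mathfrak t^M+w\qquad\text{on }\mathcal J_i,\text{ where }|\xi_i|\le2L,\ |\zeta_i|\lesssim w. \tag{4.5}
$$
For small $\mathfrak t$ this follows from $D_tc=(1+o(1))v_1'\gtrsim w/\tau+\delta\tau^{-2}\mathfrak t^{M-2}$. Elsewhere it follows from the choice of $\mathfrak f$.

**• The geometry in the past.** By (3.3), the bound (4.2) persists on $\mathcal J_0$. For $t\le t_1-\tau/3$, it also holds at the points of $\Gamma$ with $|\xi_1|\le2L$. Near $T'$ this follows from (3.1), which gives $h_j=O(N_1^C(\delta+|t-T'|^{r+1}))$ for $j\le K_1$. Earlier, it follows from Lemma A.2. That lemma also bounds the Jacobians of these points by $P^{11}$.

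Set $(\xi_0,\zeta_0)=(\xi_1,\zeta_1)$, and define the material rectangles
$$\mathcal R_0=\{|\xi_1|\le2\ell,\ |\zeta_1|\le\ell^{K_0}\},\qquad\mathcal R_i=\{|\xi_i|\le\tau^{0.48},\ |\zeta_i|\le\delta\}.$$
We have $\rho=1$ on each $4\mathcal R_i$.

At time $t_1$, the points of $4\mathcal R_0$ and the horizontal direction are within $N_1^C\ell^{K_0}$ of $\Gamma$ and its tangent. Choose the absolute integer $K_0$ large. Lemma A.1 then shows that on $4\mathcal R_0$ the flow has derivatives $\preceq1$, that $\partial_{\xi_1}$ has angle $\gtrsim\delta$ on $\mathcal J_0$, and that
$$
|\nabla\zeta_1(0,\cdot)|\lesssim\Lambda^{-1}. \tag{4.6}
$$

### 4.2. Conormal estimates

Let $\chi_i$ be a transported cutoff, equal to $1$ on $\mathcal R_i$ and supported in $2\mathcal R_i$. Let $\tilde\chi_i$ be another, equal to $1$ on $3\mathcal R_i$ and supported in $4\mathcal R_i$. Put $\psi_i=w^{\chi_i}$. On $\mathcal J_i$, for $0\le i\le m$, we use the vector fields
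$$
\mathcal Z_i=\{tD_t,\ \tilde\chi_i\partial_{\xi_i},\ \tilde\chi_i\zeta_i\partial_{\zeta_i},\ \psi_i\partial_x,\ \psi_i\partial_y\}.
$$
Their coefficients have derivatives $\preceq1$. Outside $2\mathcal R_i$ they control all spatial derivatives.

Let $Z^I$ denote a product of these fields. We write $f\in\mathcal Y(e)$ if $\|Z^If\|_{L^2L^2}\preceq e$ on every $\mathcal J_i$. We write $U\in\mathcal X(e)$ if, on every $\mathcal J_i$,
$$\|Z^I(U,U_x)\|_{L^\infty L^2}+\|Z^ID_tU\|_{L^2L^2}\preceq e.$$
Each use of the next lemma loses finitely many derivatives and moves the interior endpoints of the $\mathcal J_i$ by $O(1/P)$. We use it an absolute number of times, and suppress both effects in the notation.

**Lemma 4.1.** *Let $f\in\mathcal Y(e)$ and $f_0=0$. The solution of (2.1) with zero data satisfies $U\in\mathcal X(e)$ and $\nabla q\in\mathcal Y(e)$. Also $\vartheta\in\mathcal X(e)$, and $\vartheta$ is supported on marked trajectories.*

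*Proof.* **• The commutators.** Let $\mathcal M$ be the set of combinations of $\partial_x$ and the spatial fields of $\mathcal Z_i$, with coefficients that remain $\preceq1$ under products of fields from $\mathcal Z_i\cup\{\partial_x\}$.

If $t$ is at distance at least $\tau/6$ from all $t_j$, then $\partial_{\xi_i}$ has angle $\gtrsim\delta$ on $4\mathcal R_i$. Hence $\partial_y\in\mathcal M$. We call these times *transversal*.

On $\mathcal J_i$ with $i\ge1$, drop the index and put $\beta=(\zeta_x^2+\zeta^2+\psi^2)^{1/2}$ on $3\mathcal R_i$. Now $\zeta$ is a smooth multiple of $y-H_i$, and $w^{-1/M}\preceq1$. So (4.4) gives
$$\beta\gtrsim\delta\mathfrak t^M+|\zeta|+w,\qquad|\zeta_{xx}|\le N_1^C\beta.$$
It also shows that $\zeta_x,\zeta,\psi$ and $c$ remain $\preceq\beta$ under the same products of fields. For $c$, use $\partial_xD_t\zeta=0$.

The fields $\zeta_x\partial_y$, $\zeta\partial_y$ and $\psi\partial_y$ belong to $\mathcal M$. Hence so does $\beta\partial_y$. Modulo $\partial_x$, we have
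$$[\partial_x,\partial_\xi]=-\zeta_{xx}\partial_y,\qquad[\partial_x,\zeta\partial_\zeta]=O(N_1^C\beta)\partial_y.$$
The cutoffs contribute coefficients $O(\tau^{-0.48}\log(1/w))$.

Thus at all times $u_x\cdot\nabla$ and every $[\partial_x,Z]$ belong to $\mathcal M$. On $\mathcal J_i$ with $i\ge1$, and for spatial $Z$, the coefficients of the fields of $\mathcal Z_i$ in $[\partial_x,Z]$ are $O(\tau^{-1/2})$.

**• Short intervals.** Split $f$ by a partition of unity in time. Use one piece in each $\{|t-t_i|\le\tau/5\}$, and pieces of length $P^{-C}$ at transversal times. For each piece, solve the problem with constant density:
$$
(D_t-\partial_x^2)U=\mathbb Pf+(1-2\mathbb P)(U\cdot\nabla u). \tag{4.7}
$$
Iterated commutators of $\mathbb P$ with our fields are pseudodifferential operators of order zero, with norms $\preceq1$.

Apply $Z^I$ to (4.7) and test against $Z^IU$, using
$$[Z^I,\partial_x^2]=\partial_x[Z^I,\partial_x]+[Z^I,\partial_x]\partial_x.$$
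Argue by induction on the number of factors $tD_t$, and then on $|I|$. Terms in which a field is replaced by $\partial_x$ are controlled by the dissipation at the previous step. The remaining terms give a Gronwall rate $O(1/\tau)$ for the first kind of piece, and $\preceq1$ for the second. These rates are harmless on the respective intervals. So $Z^IU$ is $\preceq e$ in $L^\infty L^2$, and $\partial_xZ^IU$ is $\preceq e$ in $L^2L^2$.

Testing against $D_tZ^IU$, and using $u_x\cdot\nabla\in\mathcal M$, gives the other bounds defining $\mathcal X(e)$.

**• Assembly.** Just after a piece of $f$ ends, the time is transversal. Then (4.7) expresses $U_{xx}$ through conormal derivatives, and $\partial_y\in\mathcal M$. By iteration, all derivatives of $U$ are $\preceq e$. We cut $U$ off in time there.

The resulting errors in (2.1) are the cutoff term, $(\rho-1)(D_tU+U\cdot\nabla u)$ and $U\cdot\nabla\rho$. All their spatial derivatives are $\preceq e$, because $\psi_i=1$ wherever $\rho\ne1$. Proposition 2.1(a) removes them, and the equation gives the time derivatives of the correction. Summing over the pieces, whose number is $\preceq1$, concludes. ∎

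We record three consequences of the definitions, for solenoidal $U=\nabla^\perp\Psi\in\mathcal X(e)$.

Sobolev's inequality with the fields $\partial_\xi$ and $w\partial_\zeta$ loses $w^{-1/2}$. For spatial $Z$, the function $Z^IZ\Psi$ is $\preceq e$ in $H^1$ and $\preceq e/w$ in $H^2$, so the logarithmic Sobolev inequality applies to it. Thus
$$
|Z^I(U,U_x)|\preceq ew^{-1/2},\qquad|Z^IZ\Psi|\preceq e. \tag{4.8}
$$
For $t\ge T/2$ the second bound also holds for the pressure. Finally, since $U\cdot\nabla=\Psi_\xi\partial_\zeta-\Psi_\zeta\partial_\xi$,
$$
U\cdot\nabla\text{ is a combination of the fields of }\mathcal Z_i\text{ with conormal coefficients}\preceq e/w. \tag{4.9}
$$

### 4.3. The solution with a filament

Define $\tau_*$ and $W$ by
$$\delta(\tau_*/\tau)^M\tau_*^{1/2}=w,\qquad W=(\tau/\tau_*)^{1/100}.$$
Then $\tau^{1.01}\le\tau_*\le\tau^{1.009}$. We call $\{|t-t_i|\le W\tau_*\}$ the *$i$-th plateau*. At its ends, $\delta\mathfrak t^M$ equals $w^{0.99}$ up to a factor $P^{\pm C}$.

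Fix $\chi\in C_c^\infty(]-1,1[)$ with integral $1$. Let $\Theta$ range over a bounded set in a finite-dimensional subspace of $C_c^\infty(\mathbb R)$. The filament is the transported function
$$
\theta=\frac{Sw}{\ell\,\tau_*^{3/2}}\,\chi(\xi_1/\ell)\,\Theta(\zeta_1/w). \tag{4.10}
$$

**Proposition 4.2.** *The solution $(\tilde\rho,\tilde u)$ with data $(\rho_0+\theta(0),u_0)$ is smooth on $[0,T]$. It is $w^{-2}$-admissible, with the additional active interval $\bigcup_{i\ge1}\mathcal J_i$, and its $H^{K_*}$ norm is at most $w^{-C}$. Up to any prescribed absolute order,*
$$U=\tilde u-u\in\mathcal X(w^{3/2}),\qquad\|Z^I(\tilde\rho-\rho-\theta)\|_{L^\infty L^2}\preceq w^2.$$
*The bound (4.5) holds for $\tilde u$. Outside the plateaus,*
$$
|Z^I\nabla U|\preceq w^{0.01},\qquad|Z^IU|\preceq w^{1.005}. \tag{4.11}
$$

*Proof.* **• The expansion.** By (E2), on $\mathcal R_0$ each $\zeta_i$ is a smooth multiple of $\zeta_1$, up to an error $O(w^{3/2})$ with $K$ derivatives. So, on the filament, conormal regularity for every $\mathcal Z_i$ means regularity under $tD_t$, $\partial_{\xi_1}$ and $w\partial_{\zeta_1}$. Integration along trajectories preserves it, and $\theta$ has size $\preceq w^{3/2}$ in $L^2$.

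Expand (1.1) in powers of the amplitude of $\theta$. At each order, the density on the filament is found by integration along trajectories, and its product with $F$ is treated as a force. Density sources on the old marked set are smooth, and Proposition 2.1(a) applies to them. Lemma 4.1 gives the velocity. By (4.8) and (4.9), the term of order $n$ has size $\preceq w^{(n+2)/2}$.

Truncate at a large absolute order $n_0$. For the rest of this step and the next, $U$ is the approximate increment. Since $\beta\partial_y\in\mathcal M$, we have $\|Z^I\nabla U\|_{L^2}\preceq w^{0.51}$ outside the plateaus. Sobolev's inequality in $(\xi,\zeta)$ then gives (4.11).

**• Admissibility.** Along the old marked trajectories, $U$ is smooth and negligible. Near the filament, particles obey $\xi_1'=-\Psi_\zeta$ and $\zeta_1'=\Psi_\xi$, where
$$
|\Psi_\zeta|+|\Psi_{\xi\zeta}|\preceq w,\qquad|\Psi_\xi|+|\Psi_{\xi\xi}|\preceq w^{3/2},\qquad|\Psi_{\zeta\zeta}|\preceq1 . \tag{4.12}
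$$
They therefore stay in $\{|\xi_1|\le2\ell,\ |\zeta_1|\lesssim w\}$. Their Jacobians are $\preceq1$, as one sees by rescaling $\xi_1$ by a power of $P$.

On the old active intervals they shadow the centre, by Lemma A.2. So they are tilting there, by (C1), and the product of the numbers $Q_i$ is $\preceq1$.

On $\mathcal J_i$, write $\partial_x=\xi_x\partial_\xi+\zeta_x\partial_\zeta$. Then
$$U^2_x=\partial_x(\xi_x\Psi_\xi)+\zeta_{xx}\Psi_\zeta+\zeta_x\partial_x\Psi_\zeta,$$
so $|Z^IU^2_x|\preceq w^{3/2}+w\beta\preceq w^{1/2}\beta$. Together with (4.9), this preserves (4.5). With (4.11), it proves (A2).

By (4.8) and interpolation, all increments in (A1) are $\preceq w^{1/4}$, except possibly $\|\theta_x\|_{L^\infty_yL^2_x}$. For this one, note that $|\theta_x|\preceq w+|\partial_x\zeta_1|$. On a horizontal line, the part of the filament where $|\partial_x\zeta_1|\ge w^{1/4}$ has length $\preceq w^{1/2}$. Indeed, $\zeta_1$ is monotone on intervals of length $P^{-C}w^{1/4}$ about such points, with slope at least $w^{1/4}/2$. Hence this norm is also $\preceq w^{1/4}$.

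**• The exact solution.** By Lemma A.1, we may replace the approximate density by the exactly transported one. The residual is then $O(w^{n_0/2-C_j})$ in $L^2H^j$, with $C_j$ independent of $n_0$. Proposition 2.1(b) makes the remainder negligible at any prescribed absolute order. The equation controls its time derivatives. Lemma A.1 and Proposition 2.1(c) give the $H^{K_*}$ bound. ∎

### 4.4. The shear produced by the filament

Put $\nu=3/(2M+1)$ and $f=-\operatorname{sgn}F_b^1(T,z_b(T))\,|D|^{-\nu}\Theta$. Near $z_i$ we use the coordinates
$$(\mathsf x,\mathsf y)=\big((\xi_i-x_i)/w,\ \zeta_i/w\big),$$
which are constant along the flow of $u$.

**Lemma 4.3.** *For $|\mathsf x|\le P^4$ and $|\mathsf y|\le3$, the flow of $\tilde u$ across $\mathcal J_i$ is*
$$
(\mathsf x,\mathsf y)\mapsto\big(\mathsf x+S(\mu_if(\mathsf y)+o(1)),\ \mathsf y\big)+O(w^{0.001})\quad\text{in }C^{K_1}.
$$
*Here $\mu_i\asymp1$ is positive and continuous in the parameters, and the $o(1)$ depends only on $\mathsf y$. Before the first plateau and after the last, the flow is the identity up to $O(w^{0.001})$.*

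*Proof.* Outside the plateaus we use (4.11). Inside, (4.8) shows that $\mathsf y$ is conserved and that the horizontal speed is independent of $\mathsf x$, up to the allowed error. It remains to integrate $U^1$ in time near $z_i(t)$.

**• A scalar equation.** On the plateau, $|\zeta_x|\preceq w^{0.99}+|\zeta|$. So (4.8) gives $|U^2|+|q_x|\preceq w^{3/2}$, and therefore
$$|(D_t+u^1_x-\partial_x^2)U^1+\theta F^1|\preceq w^{3/2}.$$
By the maximum principle and (4.11), we may replace $U^1$ by the exact solution of this scalar equation that vanishes at the start of the plateau. By interpolation, the error is $O(w^{1.002})$ even after $K_1$ derivatives $w\partial_y$.

Now measure $(x,y)$ from $z_i(t)$. By (4.3) and (4.4), for $|x|\le\tau^{0.48}$,
$$v(t,x,0)-v(t,0,0)=\kappa_iM\delta\tau^{-1}\mathfrak t^{M-1}\,\hat x(t,x)+O(w).$$
Here $\hat x(t,0)=0$, and $\hat x_x-1$, $\tau_*^{1/2}\hat x_{xx}$ and $\tau_*\hat x_t/x$ are $O(W^{-99})$.

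Use the variables $s=(t-t_i)/\tau_*$, $X=\hat x/\tau_*^{1/2}$ and $Y=y/w$, and the unknown $\mathcal U=\tau_*U^1/(Sw)$. The rescaled source $g$ and its $Y$-derivatives are bounded in $L^1_XL^2_Y$. Energy estimates give
$$\|\partial_Y^n\mathcal U\|_{L^\infty L^2}+\|\partial_X\partial_Y^n\mathcal U\|_{L^2L^2}\lesssim W.$$
Hence $I(Y)=\int_{-W}^W\mathcal U(s,0,Y)\,ds$ is $O(W^2)$ in $H^n$. We must show that $I=\mu_if+o(1)$.

**• The dual problem.** Let $\sigma(s)=\kappa_is^M$. Let $\bar\sigma$ be its mean on $[s,s']$, and put $V(s,s')=\int_s^{s'}(\sigma-\bar\sigma)^2$. For $\phi\in C_c^\infty(]-5,5[)$, the solution of
$$p_s+\sigma'Xp_Y+p_{XX}=-\delta_0(X)\phi(Y),\qquad p|_{s=W}=0,$$
has Fourier transform in $Y$
$$
\hat p=\hat\phi(\eta)\int_s^W\frac{ds'}{\sqrt{4\pi(s'-s)}}\exp\Big(-\frac{X^2}{4(s'-s)}-\eta^2V+i\eta X(\bar\sigma-\sigma(s))\Big). \tag{4.13}
$$
Norms on polynomials of degree $M$ are equivalent. Hence
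$$(s'-s)|\bar\sigma-\sigma(s)|^2\lesssim V,\qquad V\gtrsim(s'-s)^3(|s|+|s'|)^{2M-2}.$$
It follows that $p$, $(1+|X|)p_X$ and $(1+|Y|)p_Y$ are $O(W^2\|\phi\|_{H^1})$ in $L^\infty_sL^2$. Also $Yp_X=O(W^{M+3}\|\phi\|_{H^1})$, and $p$ has Gaussian tails in $X$.

Cut $p$ off at $|x|\sim\tau^{0.48}$ and test the scalar equation against it. The true drift differs from $(0,\sigma'X)$ by
$$\big(O(W^{-99}|X|+w|Y|),\ O(\tau_*(1+|Y|))\big).$$
The diffusion coefficient and the area element differ from $1$ by $O(W^{-99})$. Therefore
$$\int I\phi\,dY=\iiint gp+O(W^{-90}\|\phi\|_{H^1}).$$
Write the triple integral as $\int I_0\phi$. Interpolation with the $H^n$ bounds gives $I-I_0=o(1)$ in $C^{K_1}([-4,4])$.

**• The limit.** The lower bound on $V$ and homogeneity give
$$\iint_{s<s'}\frac{e^{-\eta^2V}}{\sqrt{4\pi(s'-s)}}\,ds\,ds'=c_M(\kappa_i|\eta|)^{-\nu},\qquad0<c_M<\infty .$$
Moreover $\int|\hat g(s,X,\eta)|\,dX\lesssim(1+|\eta|)^{-K_1-2}$. Since $\ell,L\ll\tau_*^{1/2}$, for fixed $s$ the source $g$ is asymptotic to $-F^1\delta_0(X)\Theta(Y)$. Dominated convergence in (4.13) gives $I_0=\mu_if+o(1)$ in $C^{K_1}$, with $\mu_i=c_M\kappa_i^{-\nu}|F^1(t_i,z_*)|$. ∎

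### 4.5. The disturbance at time $T$

For a velocity $u$ and a point $z$, let $\mathcal E(u,z)$ be the vector of the numbers $D_t^l\partial_x^ju^2(T,z)$, for $1\le j\le k$ and $l<r$. Since $k$ is much larger than $K$, conormal estimates do not control it.

**Lemma 4.4.** *Let $|z-z_m(T)|\le w^{1/2}$ and $|\mathcal E(u,z)|\le w^{0.1}$. Then $|\mathcal E(\tilde u,z)-\mathcal E(u,z)|\le w^{0.15}$.*

*Proof.* Put $Y_0=L^{1.01}$ and $\tau_2=Y_0^{1/(r+1/2)}$. Centre the coordinates on the $\tilde u$-trajectory ending at $z$, and consider the box
$$\mathcal Q=\{T-\tau_2\le t\le T,\ |x|\le\tau_2^{1/2},\ |y|\le Y_0\}.$$
The first perturbation has tilted the line joining the filament to $z_m$ by an angle $\asymp\delta_1$. So $4\mathcal R_0$ lies at vertical distance $\gtrsim\delta_1L\gg Y_0$.

In $\mathcal Q$ we therefore have $\rho=\tilde\rho=1$, and derivatives of $U$ of absolute order are $O(w^{1.45})$. The function $\varpi=\operatorname{curl}U$ solves
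$$(\tilde D_t-\partial_x^2)\varpi=-U\cdot\nabla\operatorname{curl}u.$$
By the hypothesis, (3.2) and Proposition 3.1(ii),
$$\tilde c=\mu(T-t)^r(1+o(1))+O(N_1^CY_0)\quad\text{in }\mathcal Q,\qquad N_1^{-C}\le\mu\le N_1^C.$$
Thus $|\tilde c|\le Y_0\tau_2^{-0.6}$ throughout, and $|\tilde c|\ge Y_0$ unless $T-t\le\tau_2^{1+1/(4r)}$. Similarly $|\tilde c_x|+|\tilde D_t\tilde c|\le Y_0\tau_2^{-2}$.

Define
$$E_n=w^{1.45}+\sum_{j\le n}\Big(\|(Y_0\nabla)^j\varpi\|_{L^\infty L^2}+\|\partial_x(Y_0\nabla)^j\varpi\|_{L^2L^2}\Big).$$
The norms are taken on boxes comparable to $\mathcal Q$, which shrink at each of finitely many steps. We claim that $E_n\lesssim w^{1.45}\tau_2^{-9n}$ for $n\le k+3r+5$. This is known for $n\le6$. Assume it for $n-1$, so that $E_{n-1}\ll Y_0^2$.

Interior elliptic estimates control $(Y_0\nabla)^{j+1}U$ by $E_j$. The product rule then gives
$$\|(\tilde D_t-\partial_x^2)(Y_0\nabla)^j\varpi\|_{L^2}\lesssim E_j\qquad(j\le n).$$
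Cutoffs adapted to $\mathcal Q$ satisfy $|\tilde D_t\chi|+|\chi_x|^2+|\chi_{xx}|\lesssim\tau_2^{-1}$. Let $G=\chi(Y_0\nabla)^{n-1}\varpi$. Testing against $\tilde D_tG$, and then using (2.4), gives
$$
\|\tilde D_tG\|_{L^2L^2}^2+\|G_x\|^2_{L^\infty L^2}\lesssim\tau_2^{-1}E_{n-1}E_n,\qquad\|\tilde cG_y\|^2_{L^2L^2}\lesssim\tau_2^{-3}E_{n-1}^{1/2}E_n^{3/2}.
$$
On a smaller box, the local energy inequality bounds $E_n$ by a constant times
$$\tau_2^{-1/2}\|(Y_0\nabla)^n\varpi\|_{L^2L^2}+\tau_2E_n+E_{n-1}.$$
Split the time integral at $T-\tau_2^{1+1/(4r)}$ and use Young's inequality. We get
$$E_n(\text{smaller box})\le\tau_2^{1/(9r)}E_n+\tau_2^{-9}E_{n-1}.$$
Since $E_n\le w^{-C}$ by Proposition 4.2, finitely many iterations prove the claim.

Each spatial derivative thus costs at most $Y_0^{-1}\tau_2^{-9}\le L^{-1.1}$. For $l\le r$, we already know that $\partial_t^lU=O(w^{1.45})$. The vorticity equation and elliptic regularity then give, by induction on $l$,
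$$|\partial_t^l\nabla^jU(T,z)|\lesssim w^{1.45}L^{-1.1(j+2l+3)}\le w^{0.16}\qquad(j\le k+r).$$
Here we used $1.1\cdot0.55\cdot2.1<1.28$. The derivatives of $u$ at this point are $O(N_1^C)$, and the lemma follows. ∎

## 5. Proof of Theorem 1.1

### 5.1. The induction step

Put $N^+=w^{-A}$. Let $\delta_1^+$ and $P^+=P^{A^3J^2}$ be the corresponding scales.

**Proposition 5.1.** *Suppose that we have a centre of level $N$, time $T$ and slope $\pm\delta_1$, with $\Lambda\le P^{10}$. The parameters in Section 4 can be chosen so that $(\tilde\rho,\tilde u)$ has a centre of level $N^+$, time $T$ and slope $\mp\delta_1^+$, with $(P^+)^5\le\Lambda^+\le(P^+)^{10}$.*

*Proof.* By reflection, assume that the slope is $+\delta_1$.

The functionals $f(0)$, $f'(0)$ and $f^{(j)}(1)$ of $\Theta\in C_c^\infty$ are linearly independent, as one sees on the Fourier side. Choose $\Theta$ affine in $\mathsf q\in[-1,1]^{K_1}$ so that
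$$f(0)=0,\qquad f'(0)=1,\qquad f^{(j)}(1)=\mathsf q_j\quad(1\le j\le K_1).$$

**• The new centre.** Assume (E1) and (E2). Put $\mathfrak s=\delta L^{2J}$, so that $S\mathfrak s=P^{1.9-32/J}$. By (E2), the change of coordinates from $z_i$ to $z_{i+1}$ is, up to a negligible error, the affine map
$$
(\mathsf x,\mathsf y)\mapsto\big((1+o(1))\mathsf x+o(1)\mathsf y,\ \ (1+o(1))\mathfrak s\,\mathsf x+(1+o(1))\mathsf y+o(1)\big).
$$

At the start of $\mathcal J_1$, the curve $\tilde\Gamma$ contains a graph $\mathsf x=\gamma(\mathsf y)$ over $|\mathsf y|\le2$, with $\|\gamma\|_{C^{K_1}}\lesssim1/\mathfrak s$. Its slope is about $\delta L^{K_0+1}\ge\mathfrak s$.

Lemma 4.3 turns any such graph into $\mathsf x=S(\mu_if(\mathsf y)+o(1))$. In the next coordinates, its height is $S\mathfrak s(\mu_if(\mathsf y)+o(1))$. An interval near $\mathsf y=0$, of length $O(1/(S\mathfrak s))$, is thus mapped onto $[-2,2]$. Its image is a graph of the same kind, with slope $(1+o(1))\mathfrak s$. Its tangent has been stretched by $\asymp S\mathfrak s$, or by $\asymp S\delta L^{K_0+1}$ at the first step.

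After $m$ steps, $\tilde\Gamma(T)$ contains a graph $\mathsf x=S(\mu_mf(\mathsf y)+o(1))$. Let $z^+$ be its point with $\mathsf y=1$.

**• The last equations.** Consider the straight line through $z^+$ with slope $-\delta_1^+$ at time $T$. In the coordinates of $z_m$ its slope is $\asymp-\delta_1$. As a graph over $\mathsf y$, it therefore has derivatives $o(S)$. We impose
$$
\tilde\Gamma(T)\text{ has the same }K_1\text{-jet at }z^+\text{ as this line},\qquad\mathcal E(\tilde u,z^+)=0. \tag{E3}
$$
After division by $S\mu_m$, the first equations read $\mathsf q_j+o(1)=0$. The normalized vector $\mathcal E(u,z^+)$ has the form (4.1) in the reserved parameters of the first perturbation. Indeed, the second perturbation and the change of centre alter it by $o(1)$.

We now solve (E1)–(E3) together. The errors in (E2) are defined and continuous on the closed set where (E1) holds. Those in (E3) are defined on the closed set where (E1) and (E2) hold. Extend them to the whole cube by Tietze's theorem, keeping their bounds.

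The difference $\mathcal E(\tilde u,z^+)-\mathcal E(u,z^+)$ is extended separately. We extend it from the closed subset where $|\mathcal E(u,z^+)|\le w^{0.1}$, keeping the bound $w^{0.15}$ of Lemma 4.4.

Brouwer's theorem gives a zero of the extended system. At this zero (E1) holds, hence (E2) holds, and hence $|\mathcal E(u,z^+)|\le w^{0.15}$. So all the extensions agree there with the original functions, and (E3) holds.

**• Verification of (C1) and (C2).** Divide $[0,T]$ into blocks at the times $t_i-\tau/2$. Along $z^+$, the Jacobians in each block are $\preceq1$, by (4.11) and the bounds (4.12) in the coordinates $(\xi_i,\zeta_i)$. The middle blocks expand, and
$$\Lambda^+=P^{O(1)}(S\mathfrak s)^m\in[(P^+)^5,(P^+)^{10}]$$
by the choice of $m$.

On the old active intervals, $z^+$ shadows the old centre. On the new one, (4.5) applies. This gives (C1).

The centre and the old marked set have moved by much less than $N^{-2}$. The waves contribute $O(\tau_1)$ to the norm in (C2). The filament contributes at most $w^{1.4}L^{-k-3}\le w^{0.2}$. Hence (C2) holds.

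**• Verification of (C3).** Only the angle remains. Before $\mathcal J_1$ it is $\gtrsim\delta$, by (4.2) and (4.11).

On $\mathcal J_i$, consider the slope of the tang<br>ent in the coordinates $(\xi_i,\zeta_i)$. By (4.12), its absolute value is at least $P^{-C}$. It is positive before the plateau, and also after it when $i<m$. By (4.4), the slope of $\partial_{\xi_i}$ is at least $-O(w)$, and is $\preceq w^{0.99}$ on the plateau. So the angle is at least $P^{-C}\gg\delta_1^+$ until the last plateau ends.

Afterwards the slope satisfies $h_1'=\tilde c+O(h_1)$, with $h_1(T)=-\delta_1^+$. The choice of the first perturbation gives
$$\int_t^T\tilde c\ge N_1^{-C}(T-t)^{r+1}-N_1^CL,$$
and the negative part of $\tilde c$ has integral $O(N_1^CL)$. For $T-t\le L^{1/(2r)}$, (E3) and Taylor's formula give $\tilde c\ge0$. Thus $h_1\le-\delta_1^+/2$ throughout. This proves (C3). ∎

### 5.2. Passage to the limit

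Start from $(1,u_b)$ and a large $N$. Choose the initial arc so that $\Gamma(T)$ is a segment of slope $\delta_1$ through $z_b(T)$. Since $u_b^2=0$ on the axis, $z_b$ is a centre, with one block, no active interval and $\Lambda\asymp1$. Iterate Proposition 5.1. The levels grow doubly exponentially.

**• The data.** At each step the waves are $O(\tau_1)$ in $H^5$, and $\|\theta\|_{L^\infty}\preceq w$. From the second step on, $\Lambda\ge P^5$. Then (4.6) and (4.10) give
$$\|\nabla\theta(0)\|_{L^\infty}\le P^{-1/2},\qquad\|\nabla^2\theta(0)\|_{L^\infty}\le P^{2J}.$$
With $\alpha=1/(10J)$, interpolation yields $\|\theta(0)\|_{C^{1,\alpha}}\lesssim P^{-1/4}$. The initial densities therefore converge in $C^{1,\alpha}$. Their limit satisfies $\|\rho_0-1\|_{L^\infty}\le\varepsilon_0$ and equals $1$ outside a compact set.

**• The solution before $T$.** Fix $T_1<T$. For all late steps, $[0,T_1]\subset\mathcal J_0$, where $\partial_y\in\mathcal M$. The filament then contributes
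$$\|\nabla U\|_{L^\infty}\preceq w,\qquad\|\nabla^2U\|_{L^\infty}\preceq1,\qquad\|U\|_{H^2}\preceq w^{1/2}.$$
Hence the velocities converge in $C([0,T_1];H^2\cap C^{1,1/2})$.

In the same way, the accelerations converge in $L^2([0,T_1];L^2\cap L^\infty)$, and in $L^2\cap C^{1/2}$ locally uniformly for $t>0$. The limit solves (1.1), and transport preserves the $C^{1,\alpha}$ regularity of $\rho$. Since $u_{xx}=\mathbb P(\rho F)$, every term of (1.1) is continuous for $0<t<T$.

The bounds on $u$ and $u_x$ come from (A1). Uniqueness follows from the $L^2$ estimate for the difference of two solutions, which needs only $\nabla\rho,\nabla u,F\in L^1_{\rm loc}L^\infty$.

**• The singularity.** At any given step, (4.10) and Proposition 4.2 give $\|\nabla\tilde\rho(t_1)\|_{L^\infty}\gtrsim P^4$. Lemma 4.3 and $f'(0)=1$ give
$$\int_{\mathcal J_1}\|\partial_y\tilde u^1\|_{L^\infty}\,dt\gtrsim P^3.$$
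Up to the end of $\mathcal J_1$, all later steps together change $u$ and $\rho_0$ by $O((N^+)^{-A})$ in $C^1$. By Lemma A.1, both lower bounds pass to the limit.

Finally, $t_1\to T$ and $P\to\infty$ along the sequence, while $\partial_xu^2$ stays bounded. This completes the proof of Theorem 1.1. ∎

## Appendix A. Preliminary

**Lemma A.1.** *Suppose that the Jacobians of a trajectory of a solenoidal field $u$ are at most $Q$. Put $B=Q+\|u\|_{C^2}$. Change its position at one time, and the field in $C^1$, by $\eta\le B^{-C}$. Then its positions and Jacobians change by $O(B^C\eta)$. Higher derivatives of the flow along it are polynomially bounded by $Q$ and the derivatives of $u$.*

*If $g$ is supported on such trajectories, then*
$$\|g(t)\|_{H^j}\lesssim\big(Q+\|u\|_{L^\infty H^{\max(j,5)}}\big)^{C_j}\big(\|g(s)\|_{H^j}+\|D_tg\|_{L^1H^j}\big).$$

*Proof.* Variation of constants bounds the displacement $d$ by $O(Q(\eta+Bd^2))$, and a continuity argument applies. The same formula treats the Jacobians.

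Derivatives of order $j$ solve linear equations along trajectories, with propagators bounded by $Q^j$. Their sources contain only lower derivatives of the unknown. Induction on $j$ concludes. ∎

**Lemma A.2.** *Let $z_*$ have blocks as in (C1), and let $t_0$ lie in the last block. Suppose that $u$ and $\tilde u$ have spatial derivatives $O(N^C)$ near $z_*$, and differ there by $\eta\le N^{-C_n}$ in $L^1([0,t_0];C^{n+1})$.*

*Then $\Gamma(t_0)$ and $\tilde\Gamma(t_0)$ contain graphs over a segment of length $N^{-C}$ of the tangent at $z_*(t_0)$. Their $C^n$ norms are $O(N^{C_n})$, and they differ by $O(N^{C_n}\eta)$ in $C^{n-1}$.*

*Consider a point of the second graph at distance $d\le N^{-C}$ from $z_*(t_0)$. At all earlier times, its position and tangent direction were within $N^C(d+\eta)$ of those of $z_*$. Its stretching is $1+O(N^C(d+\eta))$ times that of $z_*$, and its Jacobians are $O(N^C\Lambda)$. The exponents do not depend on the number of blocks.*

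*Proof.* This is Hadamard's graph transform. Lemma A.1 treats the first and last blocks. In orthonormal frames adapted to the tangent, each other block map has the form
$$(\xi,\zeta)\mapsto(e\xi+b\zeta,\ \zeta/e)+O\big(N^C(\xi^2+\zeta^2+\eta)\big),\qquad e\ge2.5,\quad e+|b|\lesssim N.$$
For $\varrho=N^{-C}$, it preserves the class of graphs over $|\xi|\le\varrho$ with $|\gamma|\le\varrho^{3/2}$ and $|\gamma'|\le\varrho^{1/2}$.

By the chain rule, the $j$-th derivative of the new graph is at most half that of the old one, plus a polynomial in $N$ and the lower derivatives. The difference of two graphs satisfies the linearized inequality, with an additional source $N^C\eta$. Induction on $j$ and geometric sums give the bounds on the graphs.

Going back through one block, $|\xi|$ is at least halved, up to $N^C\eta$. This gives the shadowing and the comparison of stretching factors. Along the curve, the Jacobians are triangular in the adapted frames, with diagonal $(e,1/e)$. Their products are therefore $O(N^C\Lambda)$. ∎

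**Lemma A.3.** *Let $\gamma>0$. Every $g\in C_c^\infty(\mathbb R)$ can be uniformly approximated, together with its primitive from $-\infty$ and any finite number of derivatives, by linear combinations of translates of $G_\gamma$.*

*Proof.* We follow Wiener's argument. By scaling, take $\gamma=1$. Then
$$G(t)=\int_0^\infty e^{-s(t-s/2)^2-s^3/12}ds,\qquad\hat G(\eta)=\int_0^\infty\sqrt{\pi/s}\;e^{-\eta^2/(4s)-i\eta s/2-s^3/12}\,ds,$$
and $G^{(l)}=O((1+|t|)^{-2-l})$. The function $\hat G$ is continuous, analytic on each open half-line, and positive at $0$. So it is nonzero on a dense set.

Take a functional that is continuous for the stated norm and annihilates all translates of $G$. It is represented by a distribution whose derivative is a finite sum of derivatives of finite measures. The Fourier transform of this derivative is continuous and vanishes on a dense set. Hence the distribution is constant, and the constant is zero because $\int G>0$. The Hahn–Banach theorem concludes. ∎
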